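\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cofib}{cofib}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\MU}{MU_{(p)}}

\title[A chromatic total rank theorem]
      {A Chromatic Total Rank Theorem and the Number of Cells of a Type $n$ Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

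\begin{document}

\begin{abstract}
We prove that a finite $2$-local spectrum of chromatic type $n\ge1$ has at least $2^n/n$ cells.
Generalized Moore spectra have $2^n$ cells, so this determines the least possible number up to a
factor of $n$.  We also obtain an exponential lower bound at every odd prime, and an effective
Whitehead theorem for Morava $K$-theory that does not involve the dimensions of the cells.  The proof
kills about $\log_pn$ of the classes $v_j$ in complex cobordism.  It then converts modules over the
resulting ring spectrum into dg modules over a polynomial ring, preserving both homotopy groups and
rank.  There VandeBogert's total rank theorem applies.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In both commutative algebra and topology, a finite object with small support is expected to be
large.  In algebra, a free complex with nonzero finite-length homology over a regular local ring of
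dimension $d$ was conjectured to have rank at least $2^d$.  Walker~\cite{Walker} proved this for
resolutions of modules away from characteristic $2$, and Iyengar and Walker~\cite{IyengarWalker}
disproved it for general complexes in those characteristics.  VandeBogert~\cite{V} recently proved it
for all complexes and flagged differential modules in characteristic $2$.  He deduced the conjecture
of Carlsson~\cite{Carlsson} on free actions of $(\Z/2)^d$.

In stable homotopy theory the role of codimension is played by chromatic type.  The \emph{type} of a
nonzero finite $p$-local spectrum $X$ is the least $n$ with $K(n)_*X\ne0$.  Here $K(n)$ is Morava
$K$-theory and $K(0)=H\mathbb Q$.  The role of rank is played by
\[
 \beta(X)=\sum_i\dim_{\Ff_p}H_i(X;\Ff_p),
\]
the least number of cells in a $p$-local cell structure on $X$.  Mitchell~\cite{Mitchell} showed
that every type occurs.  By the periodicity theorem of Hopkins and Smith~\cite{HS}, one can start
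from the sphere and raise the type by taking the cofiber of a self-map.  This produces a
\emph{generalized Moore spectrum} of type $n$ with $2^n$ cells, the analogue of a Koszul complex.
The \emph{chromatic total rank problem} asks how much smaller a spectrum of type $n$ can be.
Ghost-map arguments, like those behind the class inequality of~\cite{ABI}, give lower bounds that are
linear in $n$.  We know of no earlier superlinear bound at any prime.  Our main theorem shows that at
the prime $2$ the Moore spectra are optimal up to a factor of $n$.

\begin{thmintro}\label{thm:two}
If $X$ is a finite $2$-local spectrum of type $n\ge1$, then $\beta(X)\ge2^n/n$.  Hence the least
number $c(n)$ of cells of such a spectrum satisfies
\[
 2^n/n\ \le\ c(n)\ \le\ 2^n,\qquad\text{and}\qquad\lim_{n\to\infty}c(n)^{1/n}=2.
\]
\end{thmintro}

The argument works at every prime, and it uses only the complex cobordism of $X$.  Let $v_0=p$, and
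let $v_j\in\pi_{2p^j-2}\MU$, for $j\ge1$, be the Hazewinkel generators.  For a perfect $\MU$-module
$L$, put $\rank(L)=\dim_{\Ff_p}\pi_*(\Ff_p\otimes_{\MU}L)$.

\begin{thmintro}\label{thm:all}
Let $p$ be a prime and $n\ge1$.  Let $L$ be a nonzero perfect $\MU$-module with $v_j^{-1}L=0$ for
$0\le j<n$.  Then $\rank(L)^{p-1}\ge p^{n-m}$ for every integer $m\ge1$ with $n\le2p^m+m-1$.
Moreover,
\[
 \rank(L)^{p-1}\ \ge\ 2p^{n-1}/n.
\]
The same inequalities hold with $\beta(X)$ in place of $\rank(L)$ for every finite $p$-local
spectrum $X$ of type at least $n$.
\end{thmintro}

The Atiyah--Hirzebruch spectral sequence bounds the type of a finite complex in terms of its
dimension.  Theorem~\ref{thm:two} bounds it logarithmically in the number of cells, whatever their
dimensions.  For $b\ge2$ write $\lambda(b)=\log_2b+\log_2\log_2b+1$.

\begin{corintro}\label{cor:type}
Let $b\ge2$.  A nonzero finite $2$-local spectrum $X$ with $\beta(X)\le b$ has type at most
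$\lambda(b)$.  Thus $K(j)_*X\ne0$ for all $j\ge\lambda(b)$.
\end{corintro}

\begin{corintro}\label{cor:whitehead}
Let $f\colon Y\to Z$ be a map of finite CW complexes whose mod-$2$ Betti numbers have combined sum at
most $b$, where $b\ge2$.  Suppose that $f$ induces an isomorphism on the $2$-primary theory $K(j)_*$
for a single $j\ge\lambda(b)$.  Then $f$ induces an isomorphism on mod-$2$ homology.
\end{corintro}

The Moore spectra show that the leading term $\log_2b$ in Corollary~\ref{cor:type} cannot be lowered.
Table~\ref{tab:status} compares these results with their algebraic counterparts.  We do not remove
the factor $n$ in Theorem~\ref{thm:two}, and we do not know whether $c(n)=2^n$.  We also make no
progress on Carlsson's conjecture at odd primes or on the rational toral rank conjecture.

\begin{table}[t]
\caption{Total rank bounds in algebra and in chromatic homotopy theory.}
\label{tab:status}
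\centering
\footnotesize
\renewcommand{\arraystretch}{1.14}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}p{.16\textwidth}
 >{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X@{}}
\toprule
Question & Complexes of codimension $d$ & Spectra and $\MU$-modules of type $n$\\
\midrule
Basic example & Koszul complex, of rank $2^d$. & Moore spectrum, with $2^n$ cells~\cite{HS}.\\
The prime $2$ & Rank at least $2^d$~\cite{V}. & At least $2^n/n$ cells (Theorem~\ref{thm:two}).\\
Odd primes & Rank below $2^d$ occurs for $d\ge8$~\cite{IyengarWalker}.
 & An exponential lower bound (Theorem~\ref{thm:all}); for modules, the optimal base is below $2$
 (Example~\ref{ex:odd}).\\
\bottomrule
\end{tabularx}
\end{table}

The link between the two columns is a comparison theorem for modules over certain ring spectra.  No
statement about supports enters it.

\begin{thmintro}\label{thm:compare}
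Let $A$ be an $\mathbb E_\infty$-ring and let $R$ be an $\mathbb E_1$-$A$-algebra with
$\pi_*R=\Ff_p[x_1,\dots,x_d]$.  Assume that each $x_i$ is the image of a class in $\pi_*A$, and that
its degree is even, positive, and at least $d-1$.  Regard $S=\pi_*R$ as a dg algebra with zero
differential.  Then for every perfect $R$-module $M$ there is a perfect dg $S$-module $P$ such that
\[
 H_*(P)\cong\pi_*M\qquad\text{and}\qquad H_*(\Ff_p\otimes^{\mathbf L}_SP)\cong\pi_*(\Ff_p\otimes_RM).
\]
The first isomorphism is one of graded $S$-modules.
\end{thmintro}

To deduce Theorem~\ref{thm:two}, we take a quotient $R$ of $MU_{(2)}$ with
$\pi_*R=\Ff_2[v_m,\dots,v_{n-1}]$.  The degree of $v_m$ grows exponentially in $m$, so the hypothesis
of Theorem~\ref{thm:compare} holds as soon as $2^m$ is about $n/2$.  If $X$ has type $n$, then $R_*X$
is finite and nonzero.  The dg module $P$ attached to $R\otimes X$ therefore has finite-length
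homology, and~\cite{V} gives
\[
 \beta(X)\ =\ \rank_R(R\otimes X)\ =\ \rank_S(P)\ \ge\ 2^{n-m}\ \ge\ 2^n/n.
\]

The proof of Theorem~\ref{thm:compare} passes through a third ring, obtained from $R$ by adjoining
new variables $x_1,\dots,x_d$ over the sphere spectrum.  It maps to $R$, by sending each new variable
to the old one.  It also maps to $S$, by truncating the coefficients $R$ to $\Ff_p$.  We filter this
ring by the degrees of the new variables, and filter $R$ and $S$ by their Whitehead towers.  Both maps
then become highly connected.  The Whitehead tower of $M$ has a cell structure with only $d+1$ layers,
by the Hilbert syzygy theorem, so it lifts along the first map.  We push the lift forward along the
second.

Algebraic models for modules over ring spectra go back to Bousfield~\cite{Bousfield} and
Franke~\cite{Franke}; see also Patchkoria~\cite{Patchkoria}.  The method of comparing truncated
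deformations is due to Pstr\k{a}gowski~\cite{Pstragowski} and
Patchkoria--Pstr\k{a}gowski~\cite{PP}, and filtered models of such deformations appear
in~\cite{GIKR}.  For ring spectra, those algebraicity theorems ask that the homotopy groups be
concentrated in degrees divisible by an integer larger than the global dimension.  This fails for our
rings at a fixed prime once $n$ is large, since the degrees of $v_m,\dots,v_{n-1}$ have greatest
common divisor $2p-2$.  What is new in Theorem~\ref{thm:compare} is that a gap below the first
generator suffices, provided the generators come from a commutative ground ring.  The use of
polynomial algebras over the sphere follows Lurie~\cite{LurieRot} and Hahn--Wilson~\cite{HW}.  The
algebraic inequality that we apply, and its proof by the Tate construction, are VandeBogert's.

\section{Quotients of cobordism and the cell bound}\label{sec:deduce}

We work in the $\infty$-category of spectra~\cite{HA} and write $\otimes$ for the smash product.
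Rings are $\mathbb E_1$-rings, modules are left modules, and all tensor products are derived.  We
identify dg algebras over $\Ff_p$ and their dg modules with the corresponding $H\Ff_p$-algebras and
modules~\cite{Shipley}.

Let $R$ be a connective ring with $\pi_0R=\Ff_p$ or $\Z_{(p)}$, and let $M$ be a perfect $R$-module.
Put
\[
 \rank_R(M)=\dim_{\Ff_p}\pi_*(\Ff_p\otimes_RM).
\]
If $M\ne0$, its lowest nonzero homotopy group is finitely generated over $\pi_0R$, so
$\rank_R(M)>0$ by Nakayama's lemma.  When $\pi_0R=\Ff_p$, we write $h(M)=\dim_{\Ff_p}\pi_*M$.

\begin{lemma}\label{lem:ring}
For $1\le m\le n$ there is an $\mathbb E_1$-$\MU$-algebra $R$ whose unit map identifies $\pi_*R$ with
$\Ff_p[v_m,\dots,v_{n-1}]$.  If $L$ is a nonzero perfect $\MU$-module with $v_j^{-1}L=0$ for
$m\le j<n$, then $M=R\otimes_{\MU}L$ satisfies
\[
 \rank_R(M)=\rank(L)\qquad\text{and}\qquad0<h(M)<\infty.
\]
\end{lemma}

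\begin{proof}
The $v_j$ with $j\ge1$ are part of a set of polynomial generators of $\pi_*\MU$ over $\Z_{(p)}$.  Let
$y_0=p$, and let $y_1,y_2,\dots$ be the generators other than $v_m,\dots,v_{n-1}$.  By a theorem of
Angeltveit~\cite[\S3]{Angeltveit}, the quotient of an $\mathbb E_\infty$-ring with even homotopy by a
homogeneous nonzerodivisor admits an $\mathbb E_1$-algebra structure over that ring.  Let $R$ be the
colimit over $i$ of the algebras $\MU/y_0\otimes_{\MU}\cdots\otimes_{\MU}\MU/y_i$.  The $y_i$ form a
regular sequence, so $\pi_*R$ is as stated.

The ranks agree because $\Ff_p\otimes_RM\simeq\Ff_p\otimes_{\MU}L$.  In particular $M\ne0$.  Since $M$
is perfect and $\pi_*R$ is Noetherian, $\pi_*M$ is finitely generated over $\pi_*R$.  For $m\le j<n$
we have $v_j^{-1}M\simeq R\otimes_{\MU}v_j^{-1}L=0$.  Thus every variable acts nilpotently on
$\pi_*M$, and $h(M)<\infty$.
\end{proof}

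The next proposition is the algebraic input.  For $p=2$ it is a case of~\cite[Theorem~A]{V}.  For odd
$p$ we repeat the argument of~\cite[Theorem~E]{V} with $C_p$ in place of $C_2$.  A bound of the same
shape for simplicial group actions is announced in~\cite{V} as joint work with Walker.  We claim no
novelty for the proposition.

\begin{proposition}\label{prop:algebra}
Let $S=\Ff_p[x_1,\dots,x_d]$, with zero differential and with generators of positive even degree.  If
$P$ is a perfect dg $S$-module with $0<h(P)<\infty$, then $\rank_S(P)^{p-1}\ge p^d$.
\end{proposition}

\begin{proof}
Put $r=\rank_S(P)$, and replace $P$ by its minimal semifree model, which has a homogeneous basis of
$r$ elements.  The differential of a basis element involves only basis elements of lower degree.
Ordering the basis by degree therefore filters $P$ by dg submodules, with $r$ subquotients that are
shifts of $S$.  Hence $h(P\otimes_SQ)\le r\,h(Q)$ for every dg module $Q$.  By induction,
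\begin{equation}\label{eq:upper}
 h(P^{\otimes p})\le r^{p-1}h(P),
\end{equation}
where tensor powers are taken over $S$.

For a perfect dg module $Q$ put $T(Q)=(Q^{\otimes p})^{tC_p}$, a complex of $\Ff_p$-vector spaces.
The functor $T$ is exact.  Indeed, for a cofiber sequence $Q'\to Q\to Q''$, the complex
$Q^{\otimes p}$ has an equivariant filtration whose outer subquotients are $Q'^{\otimes p}$ and
$Q''^{\otimes p}$.  The other subquotients are induced from the trivial group, so their Tate
constructions vanish; see~\cite[Proposition~III.1.1]{NS}.

Let $F$ be a finite free graded $S$-module with zero differential and homogeneous basis $(e_i)$.  As
a $C_p$-module, $F^{\otimes p}$ is the direct sum of $\Phi F=\bigoplus_iS\,e_i^{\otimes p}$ and a free
$S[C_p]$-module.  The action on $\Phi F$ is trivial, since the Koszul sign of a $p$-cycle equals $1$
in $\Ff_p$.  Each group $\widehat H^i(C_p;\Ff_p)$ is one-dimensional, so for every $j$
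\[
 H_j(T(F))\ \cong\ \prod_t\widehat H^{t-j}\bigl(C_p;(F^{\otimes p})_t\bigr)\ \cong\ \prod_t(\Phi F)_t.
\]
A degree-zero map $F\to F'$ with matrix $(a_{ik})$ acts on these groups through its component
$\Phi F\to\Phi F'$, which has matrix $(a_{ik}^p)$.  Thus $\Phi$ is the Frobenius pullback.

Choose a finite graded free resolution $F_\bullet\to H_*(P)$.  Realize $F_0\to H_*(P)$ by a map
$F_0\to P$, pass to its fiber, and repeat.  This gives a finite filtration of $P$ with subquotients
$\Sigma^qF_q$, whose connecting maps are the differentials of $F_\bullet$ up to sign.  Applying $T$
yields a spectral sequence converging to $H_*(T(P))$.  Each row of its first page is the complex
$\prod_t(\Phi F_\bullet)_t$.  Since $S$ is free of rank $p^d$ over its subring of $p$th powers,
$\Phi F_\bullet$ resolves a module of dimension $p^dh(P)$.  Products are exact, so the second page
lies in the column $q=0$.  Therefore
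\[
 \dim H_0(T(P))=p^dh(P).
\]

On the other hand, $P^{\otimes p}$ has a finite Postnikov tower by~\eqref{eq:upper}.  For every
finite-dimensional $\Ff_p[C_p]$-module $V$, the group $\widehat H^i(C_p;V)$ is a subquotient of $V$.
Hence $\dim H_0(T(P))\le h(P^{\otimes p})$.  Together with~\eqref{eq:upper} this gives
$p^dh(P)\le r^{p-1}h(P)$, and $h(P)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $m\ge1$ satisfy $n\le2p^m+m-1$.  If $m\ge n$, the first inequality follows from $\rank(L)\ge1$.
Otherwise take $R$ and $M$ as in Lemma~\ref{lem:ring}.  The ring $\pi_*R$ has $d=n-m$ generators.
All of them come from $\pi_*\MU$, and their degrees are at least
\[
 2p^m-2\ \ge\ n-m-1\ =\ d-1.
\]
Theorem~\ref{thm:compare} provides a perfect dg module $P$ over $S=\pi_*R$ with $0<h(P)<\infty$ and
$\rank_S(P)=\rank(L)$.  Proposition~\ref{prop:algebra} then gives $\rank(L)^{p-1}\ge p^{n-m}$.

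For the second inequality, assume first that $n\ge2$, and take the least admissible $m$.  If $m=1$,
then $p^m\le pn/2$.  If $m\ge2$, minimality gives $n>2p^{m-1}+m-2$, and again $p^m\le pn/2$.  In both
cases $p^{n-m}\ge2p^{n-1}/n$.  If $n=1$, then $\Z_{(p)}\otimes_{\MU}L$ is a rationally acyclic perfect
complex.  Its reduction modulo $p$ has Euler characteristic zero, so $\rank(L)\ge2$, as required.

Finally, let $X$ have type at least $n$ and put $L=\MU\otimes X$, so that $\rank(L)=\beta(X)$.  The
spectrum $\MU$ is a sum of shifts of $BP$ as a $BP$-module.  By~\cite[Theorem~2.1]{Ravenel},
$v_j^{-1}BP$ has the same Bousfield class as $K(0)\oplus\dots\oplus K(j)$.  Thus $v_j^{-1}L=0$ for
$0\le j<n$, and the preceding bounds apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The lower bound is Theorem~\ref{thm:all} with $p=2$.  By~\cite{HS}, a finite spectrum of type $j$ has
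a $v_j$-self-map, and the cofiber has type $j+1$ and at most twice as many cells.  Starting from the
sphere gives $c(n)\le2^n$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:type} and~\ref{cor:whitehead}]
Let $X$ have type $n$ and $\beta(X)\le b$.  We may assume $n\ge1$, so that $b\ge2^n/n$.  We claim that
$n\le2\log_2b$.  For $n\ge4$ this follows from $n\le2^{n/2}$.  For $n=3$ we have $b\ge\beta(X)\ge3$,
and for $n\le2$ we have $b\ge2$.  Consequently
\[
 n\le\log_2b+\log_2n\le\lambda(b).
\]
By~\cite[Theorem~2.11]{Ravenel}, $K(j)_*X\ne0$ for all $j\ge n$.  This proves
Corollary~\ref{cor:type}.

For Corollary~\ref{cor:whitehead}, let $X$ be the $2$-localized cofiber of $\Sigma^\infty_+f$.  Then
$\beta(X)\le b$ and $K(j)_*X=0$.  Corollary~\ref{cor:type} forces $X=0$.
\end{proof}

\begin{remark}
The first inequality of Theorem~\ref{thm:all} is often sharper than the second.  At the prime $2$ it
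gives $c(n)\ge2^{n-1}$ for $n\le4$, then $c(n)\ge2^{n-2}$ for $n\le9$, and $c(n)\ge2^{n-3}$ for
$n\le18$.
\end{remark}

\section{The filtered comparison}\label{sec:compare}

We now prove Theorem~\ref{thm:compare}, beginning with the required notation.  A \emph{filtered
spectrum} is a diagram $X=(\cdots\to X^{j+1}\to X^j\to\cdots)$.  Filtered spectra are tensored by Day
convolution.  The underlying spectrum and the associated graded,
\[
 |X|=\operatorname*{colim}_{j\to-\infty}X^j,\qquad\gr^jX=\cofib(X^{j+1}\to X^j),
\]
define symmetric monoidal functors that preserve colimits~\cite[\S3]{LurieRot}.  For a spectrum $Y$,
let $Y(j)$ be the filtered spectrum equal to $Y$ in filtrations at most $j$ and zero above.  Put
$X\langle j\rangle=X\otimes\Sigma^j\Sph(j)$, and define
\[
 \Pi_s(X)=\bigoplus_j\pi_{j+s}(X^j).
\]
A cofiber sequence of filtered spectra gives a long exact sequence of the groups $\Pi_s$.  We call
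$X$ \emph{$g$-connective} if $\Pi_s(X)=0$ for $s<g$, and \emph{connective} if this holds with $g=0$.

The connective objects form the nonnegative part of a $t$-structure.  They are generated under
colimits and extensions by the objects $\Sigma^j\Sph(j)$, so they are closed under tensor products.
On connective objects, the functor $|{-}|$ has as right adjoint the Whitehead tower
$WY=(\tau_{\ge j}Y)_j$.  Hence $W$ is lax symmetric monoidal, and $|WY|\simeq Y$.  For a connective
filtered ring $\Lambda$, ring maps $|\Lambda|\to R$ correspond to filtered ring maps $\Lambda\to WR$.
Graded spectra carry the analogous $t$-structure, in which $X$ is connective if each $X^j$ is
$j$-connective.  See~\cite[\S3.3]{Raksit} for these $t$-structures.

Let $\Lambda$ be a connective filtered ring.  A $\Lambda$-module is \emph{free} if it is a finite sum
of modules $\Lambda\langle j\rangle$.  Homotopy classes of module maps
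$\Sigma^s\Lambda\langle j\rangle\to N$ correspond to elements of $\pi_{j+s}(N^j)$.  We say that $N$
has \emph{length at most $\ell$} if there are maps
\[
 0=N_{-1}\to N_0\to\dots\to N_\ell\simeq N
\]
such that each $\cofib(N_{q-1}\to N_q)$ has the form $\Sigma^qF_q$ with $F_q$ free.  Such a module is
connective, and $|N|$ is perfect over $|\Lambda|$.

\begin{lemma}\label{lem:length}
Let $R$ be a ring with $\pi_*R=\Ff_p[x_1,\dots,x_d]$, where the $x_i$ have positive even degree.  For
every perfect $R$-module $M$, the $WR$-module $WM$ has length at most $d$.
\end{lemma}

\begin{proof}
The graded module $\pi_*M$ is finitely generated, and its projective dimension $\ell$ is at most $d$.
We show by induction on $\ell$ that $WM$ has length at most $\ell$.  If $\ell=0$, then $\pi_*M$ is
free, so $M$ is a finite sum of modules $\Sigma^jR$.  Since $W(\Sigma^jR)\simeq(WR)\langle j\rangle$,
the module $WM$ is free.

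If $\ell>0$, choose a finite sum $F$ of shifts of $R$ and a map $F\to M$ that is surjective on
homotopy.  Let $M'$ be its fiber.  The sequence $0\to\pi_*M'\to\pi_*F\to\pi_*M\to0$ is exact, so
$WM'\to WF\to WM$ is a cofiber sequence.  By induction, $WM'$ has length at most $\ell-1$, witnessed
by modules $N'_q$.  Put $N_q=\cofib(N'_{q-1}\to WF)$ for $0\le q\le\ell$.  Then $N_0=WF$ and
$N_\ell\simeq WM$.  For $q\ge1$ the cofiber of $N_{q-1}\to N_q$ is the suspension of the cofiber of
$N'_{q-2}\to N'_{q-1}$, so it has the required form.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $\Lambda\to\Lambda'$ be a map of connective filtered rings whose fiber $J$ is $g$-connective.  If
a $\Lambda'$-module $N'$ has length at most $\ell\le g+1$, then
$N'\simeq\Lambda'\otimes_\Lambda N$ for some $\Lambda$-module $N$ of length at most $\ell$.
\end{lemma}

\begin{proof}
Let $N'_q$ witness the length of $N'$.  Suppose that $q\le\ell$ and that we have constructed
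$N_{q-1}$, with $\Lambda'\otimes_\Lambda N_{q-1}\simeq N'_{q-1}$.  The fiber of $N_{q-1}\to N'_{q-1}$
is $J\otimes_\Lambda N_{q-1}$.  It is an iterated extension of objects $\Sigma^tJ\langle j\rangle$
with $t\ge0$, so it is $g$-connective.  Since $q-2<g$, the exact sequence
\[
 \Pi_{q-1}(N_{q-1})\longrightarrow\Pi_{q-1}(N'_{q-1})\longrightarrow
 \Pi_{q-2}(J\otimes_\Lambda N_{q-1})=0
\]
shows that the first map is surjective.

The module $N'_q$ is the cofiber of a map $\Sigma^{q-1}F'_q\to N'_{q-1}$ with $F'_q$ free.  This map is
given by finitely many homogeneous elements of $\Pi_{q-1}(N'_{q-1})$.  Lifting them defines a map
$\Sigma^{q-1}F_q\to N_{q-1}$, where $F_q$ is the free $\Lambda$-module with the same shifts.  Its
cofiber $N_q$ satisfies $\Lambda'\otimes_\Lambda N_q\simeq N'_q$.
\end{proof}

The next proposition constructs the intermediate ring.  It is the only place where the commutative
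ground ring $A$ is used.

\begin{proposition}\label{prop:span}
Let $R$ and $S$ be as in Theorem~\ref{thm:compare}, with $d\ge1$, and let $g$ be the least degree of
the $x_i$.  There are maps of connective filtered rings
\[
 WR\ \xleftarrow{\ \phi\ }\ B\ \xrightarrow{\ \psi\ }\ C
\]
with the following properties.
\begin{enumerate}
\item The fiber of $\phi$ is $g$-connective.
\item The ring $|C|$ is equivalent to the dg algebra $S$.
\item The graded rings $\gr WR$ and $\gr C$ are equivalent as rings under $\gr B$.  On homotopy this
equivalence is the identity of $S$.
\item The two composites $|B|\to R\to\Ff_p$ and $|B|\to S\to\Ff_p$ are homotopic ring maps.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_i$ be the degree of $x_i$.  Let $U_i$ be the free $\mathbb E_1$-algebra in filtered spectra on
$\Sigma^{a_i}\Sph(a_i)$, and put $U=U_1\otimes\dots\otimes U_d$.  As a filtered spectrum, $U$ has one
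summand $\Sigma^w\Sph(w)$ for each monomial of degree $w$ in $S$.  Define
\[
 B=R(0)\otimes U,\qquad C=\Ff_p(0)\otimes U,
\]
and let $\psi$ be induced by the truncation $R\to\pi_0R=\Ff_p$.  Both rings are connective.  The ring
$|C|$ is the tensor product over $\Ff_p$ of free associative algebras on one even generator each.
This proves~(2).

Each $|U_i|$ is free on a sphere of dimension $a_i$, so a lift of $x_i$ to $\pi_*A$ determines a ring
map $|U_i|\to A$.  Since $A$ is an $\mathbb E_\infty$-ring, the multiplication $A^{\otimes d}\to A$ is
a ring map.  Since $R$ is an $A$-algebra, the action $R\otimes A\to R$ is a ring map as well.  We thus
obtain a ring map
\[
 |B|=R\otimes|U|\longrightarrow R\otimes A\longrightarrow R,
\]
and we let $\phi\colon B\to WR$ be its adjoint.

To prove~(1), note that
\[
 \pi_{j+s}(B^j)=\bigoplus_{w\ge j}\pi_{j+s-w}(R)\otimes S_w.
\]
For $s\ge0$, the map $\phi$ sends this group to $\pi_{j+s}(\tau_{\ge j}R)=S_{j+s}$ by multiplication.
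It is surjective, because the summand with $w=j+s$ maps isomorphically.  Every other nonzero summand
has $0<j+s-w\le s$.  Since $\pi_eR=0$ for $0<e<g$, there is no such summand when $s<g$.  Therefore
$\Pi_s(\phi)$ is surjective for all $s$ and bijective for $s<g$, which gives~(1).

For~(3), observe that $\gr^jB$ is a sum of copies of $\Sigma^jR$ indexed by the monomials of degree
$j$.  It is $j$-connective, with $\pi_j=S_j$.  The spectra $\gr^jWR$ and $\gr^jC$ have homotopy $S_j$
concentrated in degree $j$.  Both $\gr^j\phi$ and $\gr^j\psi$ induce the identity of $S_j$ on $\pi_j$.
Thus each of $\gr\phi$ and $\gr\psi$ exhibits its target as the truncation $\tau_{\le0}\gr B$, for the
$t$-structure on graded spectra described above.  Truncation of connective objects is a localization
compatible with the tensor product.  Hence this truncation is unique as a ring under
$\gr B$~\cite[Proposition~2.2.1.9]{HA}, and~(3) follows.

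Finally, $|B|$ is connective, and $\pi_0|B|=\Ff_p$ because all $a_i$ are positive.  Both composites
in~(4) are therefore the truncation map $|B|\to\pi_0|B|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
If $d=0$, then $R\simeq\Ff_p$ and we take $P=M$.  Assume $d\ge1$, and keep the notation of
Proposition~\ref{prop:span}.  By hypothesis $d\le g+1$.  Lemmas~\ref{lem:length} and~\ref{lem:lift}
give a $B$-module $N$ of length at most $d$ with
\[
 WR\otimes_BN\simeq WM.
\]
Put $Q=C\otimes_BN$ and $P=|Q|$.  Then $Q$ is connective, and $P$ is a perfect module over
$|C|\simeq S$.  Passing to underlying spectra gives $M\simeq R\otimes_{|B|}|N|$ and
$P\simeq S\otimes_{|B|}|N|$.  By Proposition~\ref{prop:span}(4),
\[
 \Ff_p\otimes_SP\ \simeq\ \Ff_p\otimes_{|B|}|N|\ \simeq\ \Ff_p\otimes_RM.
\]
This is the second isomorphism of the theorem.

For the first, Proposition~\ref{prop:span}(3) gives equivalences of graded modules
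\[
 \gr Q\ \simeq\ \gr C\otimes_{\gr B}\gr N\ \simeq\ \gr WR\otimes_{\gr B}\gr N\ \simeq\ \gr WM.
\]
Hence $\gr^jQ$ has homotopy $\pi_jM$, concentrated in degree $j$.  For $i<j$ the groups
$\pi_j\gr^iQ$ and $\pi_{j+1}\gr^iQ$ vanish, so $\pi_j(Q^{i+1})\to\pi_j(Q^i)$ is bijective.  It follows
that $\pi_j(Q^j)\to\pi_jP$ is bijective.  Since $Q^{j+1}$ is $(j+1)$-connective, the map
$\pi_j(Q^j)\to\pi_j\gr^jQ$ is bijective too.  We obtain isomorphisms
\[
 H_*(P)\ \xleftarrow{\ \cong\ }\ \Pi_0(Q)\ \xrightarrow{\ \cong\ }\ \bigoplus_j\pi_j\gr^jQ\ \cong\ \pi_*M,
\]
and all of them respect the action of $\Pi_0(C)=S$.
\end{proof}

\begin{remark}
The factor $n$ in Theorem~\ref{thm:two} comes entirely from the inequality $\ell\le g+1$ in
Lemma~\ref{lem:lift}.  To lift a cell structure of length about $n$, we discard the variables
$v_0,\dots,v_{m-1}$ of degree below about $n$.  Each discarded variable costs a factor of $2$.
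\end{remark}

\begin{example}\label{ex:odd}
For odd $p$, the lower bound $2^n/n$ fails for $\MU$-modules.  We transplant the construction of
Iyengar and Walker~\cite{IyengarWalker}.  Fix eight distinct positive indices $j_1,\dots,j_8$.  Choose
powers $w_i$ of the $v_{j_i}$ that all have the same degree $D$.  Each quotient $\MU/w_i$ has the
Bockstein self-map
\[
 \partial_i\colon\MU/w_i\longrightarrow\Sigma^{D+1}\MU\longrightarrow\Sigma^{D+1}\MU/w_i.
\]
Let $K$ be the tensor product of these quotients over $\MU$.  Let $L'$ be the cofiber of
\[
 \omega=\partial_1\partial_2+\partial_3\partial_4+\partial_5\partial_6+\partial_7\partial_8\colon
 K\longrightarrow\Sigma^{2D+2}K.
\]
Then $v_{j_i}^{-1}L'=0$ for each $i$.  The vector space $\pi_*(\Ff_p\otimes_{\MU}K)$ is free of rank
one over the exterior algebra on $\partial_1,\dots,\partial_8$.  In odd characteristic, multiplication
by $\omega$ on this algebra has maximal rank in every exterior degree~\cite[\S2]{IyengarWalker}.  Its
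kernel and cokernel therefore each have dimension $\binom84+\binom83=126$, and $\rank(L')=252$.

Now split $\{1,\dots,8k\}$ into $k$ blocks of eight.  Tensor the $k$ resulting modules together and
with $\MU/p$.  This gives a module $L$ as in Theorem~\ref{thm:all}, with $n=8k+1$ and
\[
 \rank(L)=2\cdot252^k.
\]
This is exponentially smaller than $2^n=2\cdot256^k$.  So for perfect $\MU$-modules of type $n$, the
least rank is $2^{n-o(n)}$ if and only if $p=2$.  We do not know whether these modules can be realized
by finite spectra.
\end{example}

\end{document}
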